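\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\def\re{{\mathbb R}}
\def\ga{\gamma}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\fd{{\mathfrak d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}

\begin{document}
\title[Hopf rigidity of Minkowski billiards]{Hopf rigidity of Minkowski billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} Let $K$ and $T$ be planar convex bodies with $C^2$ boundaries of
positive curvature. Consider the billiard in $K$ in which lengths are measured by the
support function of $T$. We prove that it has no conjugate points if and only if $K$ and
$T$ are dual ellipses. Consequently the Euclidean disc is, up to affine changes, the only
totally integrable Minkowski billiard. No symmetry is assumed of the table or of the norm.

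The proof gives an explicit lower bound, independent of curvature, for the proportion of
orbits which are not locally maximizing. It also shows that the disc is determined
among all smooth Minkowski billiards by its marked length spectrum.
\end{abstract}

\maketitle

\section{Introduction}

A billiard ball in a Euclidean disc meets the boundary at the same angle at every bounce.
The phase space is therefore an annulus filled by invariant circles, and every
orbit segment is the longest among nearby inscribed polygonal lines with the same endpoints
and the same number of edges. An ellipse with distinct foci is also integrable, but it
has neither property, because of the orbits which pass between the foci.
M. Bialy \cite{B1} proved that each of the two properties characterizes
the disc among convex Euclidean tables. This is the billiard counterpart of
E. Hopf's theorem \cite{H} that two-dimensional tori without conjugate points are flat.

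Here we allow the norm to vary along with the table. Let $K\subset\re^2$ and
$T\subset(\re^2)^*$ be compact convex bodies. We assume throughout that their boundaries
are $C^2$ curves of positive curvature. The length of a vector $v$ is defined to be
\[h_T(v):=\max_{p\in T}\langle v,p\rangle .\]
If $T$ contains the origin in its interior, this is a norm, possibly non-symmetric,
with dual unit ball $T$. The orbits of the {\it Minkowski billiard} $(K,T)$ are the
polygonal lines inscribed in $\partial K$ whose length is critical with respect to each
vertex. These billiards were studied systematically by E. Gutkin and
S. Tabachnikov \cite{GT}. They describe the characteristic flow on the boundary of
the Lagrangian product $K\times T\subset \re^4$, and for this reason they play a role
in the study of symplectic capacities and of Mahler's conjecture \cite{AO,AKO}.

The phase space $\cP$ consists of the pairs $(q,p)\in\partial K\times\partial T$ for
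which the outer normal of $T$ at $p$ points into $K$ at $q$. It is an open annulus, and
the billiard map preserves the {\it Liouville measure} $\mu$ given by the
restriction of the symplectic form. To each finite orbit segment we associate the Hessian of its
length with respect to the interior vertices. The endpoints of the segment are {\it conjugate} if
this Hessian is degenerate. An orbit is {\it locally maximizing} if the Hessians
of all its segments are negative semidefinite. The billiard is {\it totally integrable} if
every point of $\cP$ lies on an invariant curve which is the graph of a continuous function over
$\partial K$. (By Birkhoff's theorem, every non-contractible invariant simple closed
curve is such a graph; cf. \cite{MF}.)

Translating or dilating $K$ or $T$ does not affect the dynamics, and neither does replacing
$(K,T)$ by $(AK,(A^{*})^{-1}T)$ for an invertible linear map $A$. We call $K$ and $T$
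{\it dual ellipses} if these operations turn both into Euclidean discs.
In other words, $K$ is an ellipse and $T$ is homothetic to the polar of $K$ with respect to its centre.

Are dual ellipses the only totally integrable Minkowski billiards? This is the Hopf
rigidity problem for Minkowski billiards, the global form of Birkhoff's conjecture in this
setting. The answer is known to be yes in two cases. One is Bialy's theorem, in which
$T$ is an ellipse. In the other, $T$ is $K$ turned through a right angle. The billiard is
then essentially the square of the symplectic billiard of \cite{AT}, whose rigidity was proved by
L. Baracco and O. Bernardi \cite{BB}. In both cases only one curve is unknown.
As far as we know, the problem has remained open for two unrelated curves, and we solve it here.

Our argument resembles the scheme by which G.P. Paternain \cite{P} characterized horocycle flows among magnetic
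flows on surfaces. He integrates the Riccati equation of a Green bundle against the Liouville
measure. He then uses a symplectic invariant, the action of that measure, together with the
Cauchy--Schwarz inequality, to obtain the opposite inequality; equality singles out the homogeneous model.
For a Minkowski billiard the action of $\mu$, that is, the integral of the length of the chord,
is $2|K||T|$, where $|\cdot|$ denotes area. We shall see that the terms of the integrated Riccati
equation compare with $|K||T|$ through a single affine invariant of the pair, which we now define.

Among the images of $K$ under $SL(2,\re)$ there is one of least Euclidean perimeter, unique
up to rotation (cf. Subsection \ref{position}). If $K$ itself is this image, we say that it is in
{\it minimal position}. Let $I(K)$ be the least perimeter divided by $\sqrt{4\pi|K|}$.
By the isoperimetric inequality $I(K)\geq 1$, with equality only for ellipses.
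Choose unimodular coordinates in which $K$ is in minimal position, and write $T=BT_0$ in the dual
coordinates, with $T_0$ in minimal position and $B\in SL(2,\re)$.
Let $e^{\pm\theta}$, $\theta\geq 0$, be the singular values of $B$, and set
\[\fd(K,T):=I(K)\,I(T)\,\cosh 2\theta .\]
Then $\fd(K,T)\geq 1$, and equality holds exactly when $K$ and $T$ are dual ellipses.

\medskip

\noindent {\bf Proposition.} {\it Let $\Delta\subset\cP$ be the set of points whose orbits
are not locally maximizing. Then
\[\frac{\mu(\Delta)}{\mu(\cP)}\geq \frac14\left(1-\frac{1}{\fd(K,T)}\right).\]
}

\medskip

The solution of the rigidity problem follows.

\medskip

\noindent {\bf Theorem A.} {\it For a Minkowski billiard $(K,T)$ the following are equivalent:
\begin{enumerate}
\item there are no conjugate points;
\item every orbit is locally maximizing;
\item the billiard is totally integrable;
\item $K$ and $T$ are dual ellipses.
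\end{enumerate}
}

\medskip

Thus the rigidity concerns the norm as much as the table. If the norm does not come from
an inner product (up to adding a linear function), then {\it every} table has conjugate points.
The Proposition is also a stability statement. If $\Delta$ has relative measure $\varepsilon<1/4$, then
each of $I(K)$, $I(T)$ and $\cosh2\theta$ is at most $(1-4\varepsilon)^{-1}$.

Our second application concerns the lengths of periodic orbits.
For a rational number $m/n\in(0,1)$ in lowest terms, let $\beta(m/n)$ be $1/n$ times the maximal length
of a closed inscribed polygon with $n$ edges which winds $m$ times around $K$.
This {\it marked length spectrum} extends to a continuous concave function on $[0,1]$ which vanishes at
the endpoints. Up to sign, it is Mather's minimal average action \cite{MF,S}.
For the Euclidean unit disc, $\beta(\rho)=2\sin\pi\rho$.

\medskip

\noindent {\bf Theorem B.} {\it Suppose that $\partial K$ and $\partial T$ are $C^{\infty}$.
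If $\beta$ is differentiable at every rational point of $(0,1)$, then $K$ and $T$ are dual ellipses.
In particular, this is the case if $(K,T)$ has the marked length spectrum of a Euclidean disc.
}

\medskip

For the Euclidean norm, Theorem B is the known combination of Bialy's theorem with a
theorem of J. Mather \cite{Ma}; see \cite{S}. Our deduction from Theorem A follows the same lines.

The discrete form of Hopf's method is due to Bialy \cite{B1}, and M. Wojtkowski \cite{W} gave
a second proof of his theorem. Bialy later treated magnetic billiards \cite{B3}, billiards on the
hemisphere and in the hyperbolic plane \cite{B4}, and outer billiards \cite{B6}. In \cite{B5}
he obtained lower bounds for $\mu(\Delta)$ in the Euclidean case. For the continuous method in
higher-dimensional magnetic systems, see \cite{AMT}. The idea of making an affine
normalization before applying the isoperimetric inequality is taken from \cite{BB}.

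The new step is to keep the momentum as an independent variable in the second variation.
The integrated Riccati equation then involves $K$ and $T$ symmetrically, and their only
interaction is the trace of a product of two matrices, one for each curve. This allows us to
normalize the two bodies by {\it different} affine maps. The trace measures the
discrepancy between these maps, and this is what forces the two ellipses to be dual.

Our hypotheses concern the whole phase space. We do not treat Minkowski billiards which are integrable
only near the boundary, as M. Bialy and A. Mironov \cite{BM} do for centrally symmetric Euclidean tables.

\section{Geometric preliminaries}

We use coordinates to identify $\re^2$ with its dual. We write $J$ for the rotation by $\pi/2$ and
$[v,v']=\langle Jv,v'\rangle$ for the determinant. Let $\ga(s)$ and $\tau(t)$ be regular
counterclockwise $C^2$ parametrizations of $\partial K$ and $\partial T$.
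They are arbitrary for the moment. Put
\[w(s,t):=\langle\ga'(s),\tau'(t)\rangle,\qquad d\mu=|w|\,ds\,dt .\]
The outer normal of $T$ is $-J\tau'$ and the inner normal of $K$ is $J\ga'$.
Hence $\cP=\{w<0\}$. We shall work on the larger set
$\cQ:=\{w\neq0\}\subset\partial K\times\partial T$, in which $\{w>0\}$ represents the
incoming directions.

\subsection{Two involutions}
Fix $t$. The function $y=\langle\ga(s),\tau'(t)\rangle$ has derivative $w$, which vanishes at
exactly two points of $\partial K$. So $y$ maps each of the arcs $\{w<0\}$ and $\{w>0\}$
diffeomorphically onto the same open interval. Let $\sigma_K(s,t)=(s^*,t)$ be the involution of
$\cQ$ which exchanges the two points with the same value of $y$. It changes the sign of $w$, and
it preserves $\mu$ because $|w|\,ds=|dy|$. In the same way, the function
\[x=\langle\ga'(s),\tau(t)\rangle\]
with $s$ fixed defines a $\mu$-preserving involution $\sigma_T(s,t)=(s,t^*)$.

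If $w(s,t)<0$, the chord $\ga(s^*)-\ga(s)$ is a positive multiple of $-J\tau'(t)$,
so its length is $\langle \ga(s^*)-\ga(s),\tau(t)\rangle$. The function
\[L(s,s'):=h_T(\ga(s')-\ga(s))\]
is $C^2$ off the diagonal. If $t$ is the momentum of the chord from $\ga(s)$ to $\ga(s')$, then
\begin{equation}
\partial_1L=-\langle\ga'(s),\tau(t)\rangle,\qquad \partial_2L=\langle\ga'(s'),\tau(t)\rangle .
\label{gen}
\end{equation}
The reflection law therefore says that $x$ is the same before and after a bounce, and the
billiard map is $\sigma_T\circ\sigma_K:\cP\to\cP$.

Define $F:\cQ\to\cQ$ to be $\sigma_K$ on $\{w<0\}$ and $\sigma_T$ on $\{w>0\}$.
Then $F$ is a homeomorphism which preserves $\mu$, and the billiard map is $F^2|_{\cP}$.
The $F$-orbit of a point $z_0\in\cP$ has the form
\[z_{2j}=(s_j,t_j),\qquad z_{2j+1}=(s_{j+1},t_j).\]

\subsection{The second variation}
The length of an inscribed polygonal line is the maximum, over the variables $t_j$, of
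\[{\mathcal A}=\sum_j\langle\ga(s_{j+1})-\ga(s_j),\tau(t_j)\rangle .\]
Define two positive, bounded, continuous functions on $\cQ$ by $e:=|w|$ and
\[a(s,t):=\begin{cases}
|\langle\ga''(s),\tau(t)-\tau(t^*)\rangle| & \text{if } w<0,\\
|\langle\ga(s)-\ga(s^*),\tau''(t)\rangle| & \text{if } w>0.
\end{cases}\]
Along an orbit, $\partial^2{\mathcal A}/\partial t_j^2=-a(z_{2j+1})$, since $t_j$ is a maximum.
The covector $\tau(t_{j-1})-\tau(t_j)$ annihilates $\ga'(s_j)$ and is positive on the incoming chord.
It is thus an outer normal of $K$, and $\partial^2{\mathcal A}/\partial s_j^2=-a(z_{2j})$.
The only non-zero mixed derivatives are
\[\frac{\partial^2{\mathcal A}}{\partial s_j\partial t_j}=-w(z_{2j})=e(z_{2j}),\qquad
\frac{\partial^2{\mathcal A}}{\partial s_{j+1}\partial t_j}=w(z_{2j+1})=e(z_{2j+1}).\]
Writing $\xi_{2j}=\delta s_j$ and $\xi_{2j+1}=\delta t_j$, we find that minus the Hessian
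of ${\mathcal A}$ is
\begin{equation}
Q(\xi)=\sum_k \big(a(z_k)\,\xi_k^2-2\,e(z_k)\,\xi_k\xi_{k+1}\big).
\label{form}
\end{equation}
Minus the Hessian of the length is obtained by minimizing $Q$ over the odd variables.
This has two consequences. First,
\begin{equation}
\partial_1\partial_2L(s_j,s_{j+1})=\frac{e(z_{2j})\,e(z_{2j+1})}{a(z_{2j+1})}>0,
\label{twist}
\end{equation}
so the billiard map is a twist map. Second, an orbit is locally maximizing if and only if
$Q(\xi)\geq0$ for all finitely supported $\xi$.

\begin{Lemma} Along a locally maximizing orbit, $Q(\xi)>0$ for every finitely supported $\xi\neq0$.
In particular, such an orbit has no conjugate points.
\label{definite}
\end{Lemma}

\begin{proof} If $Q(\xi)=0$, then $\xi$ lies in the kernel of the semidefinite form $Q$.
If $k$ is the last index with $\xi_k\neq0$, the $(k+1)$-st equation of the kernel reads
$e(z_k)\xi_k=0$, which is absurd.
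\end{proof}

\subsection{Minimal position}\label{position}
The following facts go back to C. Petty \cite{Pe}. We include the short proof.

\begin{Lemma} The function $A\mapsto\per(AK)$ has a minimum on $SL(2,\re)$, and the minimizer is unique up to
composition with a rotation. If $K$ is in minimal position, then $\partial K$ has a
parametrization $\ga$ of constant speed $\sqrt{|K|}$, and it satisfies
\[\int[\ga',\ga'']\,ds=2\pi|K|,\qquad
\int\ga'\otimes\ga'\,ds=\sqrt{\pi}\,|K|\,I(K)\,{\rm Id}.\]
Its parameter interval has length $\sqrt{4\pi}\,I(K)$.
\label{petty}
\end{Lemma}

\begin{proof} Since $K$ contains a disc, $\per(AK)\to\infty$ as $\|A\|\to\infty$, so there is a minimum.
Let $X\neq 0$ be symmetric and traceless. In a basis of eigenvectors of $X$,
\[\per(e^{rX}K)=\int\big(e^{2\lambda r}\ga_1'^{\,2}+e^{-2\lambda r}\ga_2'^{\,2}\big)^{1/2}ds,\]
which is a strictly convex function of $r$. Together with the polar decomposition, this gives uniqueness.

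If $K$ is in minimal position and $\ga$ has constant speed, the vanishing of the derivative at $r=0$
says that $\int\langle X\ga',\ga'\rangle\,ds=0$ for all such $X$.
Hence $\int\ga'\otimes\ga'\,ds$ is a multiple of the identity. For speed $\sqrt{|K|}$, the parameter
interval has length $\per(K)/\sqrt{|K|}=\sqrt{4\pi}\,I(K)$, so the trace of this
matrix is $\sqrt{4\pi}\,|K|\,I(K)$. Finally, $[\ga',\ga'']/|\ga'|^2$ is the derivative of the angle of $\ga'$,
and its integral is $2\pi$.
\end{proof}

\section{Proof of the Proposition}

Let $\cS:=\cQ\setminus(\Delta\cup F(\Delta))$. This is the $F$-invariant set formed by the locally
maximizing orbits, and it is closed in $\cQ$. We first solve the Riccati equation of (\ref{form}) on $\cS$.
The solution plays the role of the slope of a Green bundle.

\begin{Lemma} There is a measurable function $u$ on $\cS$ such that $0<u\leq a$ and
\begin{equation}
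u\circ F+\frac{e^2}{u}=a\circ F .
\label{riccati}
\end{equation}
\end{Lemma}

\begin{proof} Define $u_1:=a$ and
\[u_{n+1}(Fz):=a(Fz)-\frac{e(z)^2}{u_n(z)} .\]
The number $u_n(z)$ is the last pivot in Gaussian elimination for the matrix of $Q$ on the
$n$ variables attached to $F^{-n+1}z,\dots,z$. By Lemma \ref{definite} this matrix is positive definite.
So all the $u_n$ are well defined, continuous and positive on $\cS$. We have $u_2<u_1$, and
induction gives $u_{n+1}<u_n$. The positivity of $u_{n+1}\circ F$ also gives
$u_n>e^2/(a\circ F)$. The sequence thus decreases to a positive limit $u$, which satisfies (\ref{riccati}).
\end{proof}

All the terms of (\ref{riccati}) are positive and bounded. Integrating over $\cS$ and using the
invariance of $\mu$, we obtain
\begin{equation}
\int_{\cS}a\,d\mu=\int_{\cS}\Big(u+\frac{e^2}{u}\Big)d\mu\geq 2\int_{\cS}e\,d\mu .
\label{hopf}
\end{equation}
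Over the whole of $\cQ$, both integrals can be computed.

\begin{Lemma} Let $M=\int\ga'\otimes\ga'\,ds$ and $N=\int\tau'\otimes\tau'\,dt$. Then
\[\int_{\cQ}a\,d\mu=|T|\int[\ga',\ga'']\,ds+|K|\int[\tau',\tau'']\,dt,\qquad
\int_{\cQ}e\,d\mu=\tr(MN).\]
\label{integrals}
\end{Lemma}

\begin{proof} Fix $s$, and let $t$ run over the arc $\{w<0\}$. The vector $\tau(t)-\tau(t^*)$ is a chord of $T$
orthogonal to $\ga'(s)$. If $c$ is its Euclidean length, then
$a=c\,[\ga',\ga'']/|\ga'|$. Now $x/|\ga'|$ is a Euclidean coordinate in the direction
orthogonal to these chords, and $|w|\,dt=|dx|$. Each chord occurs once, so
$\int c\,|w|\,dt=|\ga'|\,|T|$. Therefore
\[\int_{\{w<0\}}a\,d\mu=|T|\int[\ga',\ga'']\,ds .\]
The integral over $\{w>0\}$ is found by exchanging the roles of $K$ and $T$. Finally,
\[\int_{\cQ}e\,d\mu=\iint\langle\ga'(s),\tau'(t)\rangle^2\,ds\,dt=\tr(MN).\qedhere\]
\end{proof}

The measure $\mu$ and the set $\Delta$ do not depend on the parametrizations, so we are free to choose them.
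Take coordinates in which $K$ is in minimal position, and write $T=BT_0$ as in the Introduction.
Let $\ga$ and $\tau_0$ be the parametrizations of $\partial K$ and $\partial T_0$ given by
Lemma \ref{petty}, and put $\tau:=B\tau_0$. Since $\det B=1$, we have
$[\tau',\tau'']=[\tau_0',\tau_0'']$. Moreover
\[M=\sqrt{\pi}\,|K|\,I(K)\,{\rm Id},\qquad N=\sqrt{\pi}\,|T|\,I(T)\,BB^{*},\]
and $\tr(BB^*)=2\cosh2\theta$. With $\fd=\fd(K,T)$, Lemma \ref{integrals} becomes
\[\int_{\cQ}a\,d\mu=4\pi|K||T|,\qquad 2\int_{\cQ}e\,d\mu=4\pi|K||T|\,\fd .\]
Comparing with (\ref{hopf}), we conclude that
\begin{equation}
\int_{\cQ\setminus\cS}(2e-a)\,d\mu\geq 4\pi|K||T|\,(\fd-1).
\label{defect}
\end{equation}

It remains to turn this into a bound for the measure. We have $a>0$ and
$e\leq E:=e^{\theta}\sqrt{|K||T|}$. (In $e^{\theta}$ the letter $e$ is, of course, the base of the exponential.)
By (\ref{defect}),
\[\mu(\cQ\setminus\cS)\geq\frac{2\pi|K||T|\,(\fd-1)}{E}.\]
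The lengths of the two parameter intervals are given by Lemma \ref{petty}, so
\[\mu(\cQ)\leq 4\pi\,I(K)\,I(T)\,E .\]
Since $\mu(\cQ\setminus\cS)=2\mu(\Delta)$, $\mu(\cQ)=2\mu(\cP)$ and $e^{2\theta}\leq2\cosh2\theta$,
\[\frac{\mu(\Delta)}{\mu(\cP)}\geq\frac{\fd-1}{2\,e^{2\theta}I(K)I(T)}\geq\frac{\fd-1}{4\,\fd}.\]
This proves the Proposition.

\section{Proof of Theorem A}

The two lemmas of this section are standard for twist maps. We prove them because our norms need not be symmetric.

\begin{Lemma} If there are no conjugate points, then every orbit is locally maximizing.
\label{connected}
\end{Lemma}

\begin{proof} Fix $n\geq2$. For $z\in\cP$, let $H(z)$ be the Hessian of the length of the segment
with $n$ edges which starts at $z$. It is non-degenerate and depends continuously on $z$.
As $\cP$ is connected, the signature of $H(z)$ is constant. It is therefore enough to find one $z$
with $H(z)\leq0$.

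Fix two points of $\partial K$, and maximize the length over all inscribed polygonal lines with $n$ edges
joining them. We have $h_T(v+v')<h_T(v)+h_T(v')$ whenever $v$ and $v'$ are linearly independent, or are non-zero and opposite.
If two consecutive vertices of the maximizer coincided, one of them would be an interior vertex.
Moving it to a point of $\partial K$ different from both of its neighbours would increase the length.
Hence consecutive vertices are distinct, and the maximizer is an orbit segment with negative semidefinite Hessian.
\end{proof}

From now on let $\ga$ have period one. We lift $s$ to $\re$, regard $L$ as a function on the strip
$s\leq s'\leq s+1$, and use $(s,x)$ as coordinates on $\cP$. In these coordinates
\[\cP=\{-h_T(-\ga'(s))<x<h_T(\ga'(s))\},\qquad d\mu=ds\,dx .\]
An invariant graph can be written as $\Gamma=\{x=U'(s)\}$ with $U\in C^1(\re)$.
The billiard map induces on $\Gamma$ a homeomorphism of the circle without fixed points.
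This lifts to an increasing homeomorphism $\psi$ of $\re$ with $s<\psi(s)<s+1$.

\begin{Lemma} There is a constant $b$ such that
\[L(s,s')\leq U(s')-U(s)+b,\]
with equality if $s'=\psi(s)$. In particular, every orbit on $\Gamma$ is locally maximizing.
\label{graph}
\end{Lemma}

\begin{proof} Let $D(s,s'):=L(s,s')+U(s)-U(s')$. By (\ref{gen}), both partial derivatives of $D$
vanish on the graph of $\psi$. Thus
\[\partial_2D(s,s')=\partial_2L(s,s')-\partial_2L(\psi^{-1}(s'),s'),\]
and by (\ref{twist}) this has the sign of $s-\psi^{-1}(s')$. It follows that $D(s,\cdot)$ attains its
maximum $b(s)$ at $\psi(s)$. For small $r$, the difference $b(s+r)-b(s)$ lies between
\[D(s+r,\psi(s))-D(s,\psi(s))\quad\text{and}\quad D(s+r,\psi(s+r))-D(s,\psi(s+r)).\]
Both are $o(r)$, so $b$ is constant. Summing the inequality along a polygonal line, we see that
an orbit segment on $\Gamma$ maximizes length among the lifted lines with the same endpoints and the same number of edges.
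\end{proof}

We can now prove Theorem A. Conditions (1) and (2) are equivalent by Lemmas \ref{definite} and \ref{connected}.
If (2) holds, then $\Delta$ is empty and the Proposition gives $\fd(K,T)=1$. This means that $K$ and $T_0$ are
discs and that $B$ is a rotation, which is (4). If (4) holds, the billiard is that of a Euclidean disc, and so
(3) holds. Finally, (3) implies (2) by Lemma \ref{graph}.

\section{Proof of Theorem B}

We use the following theorem of Mather \cite{Ma} on exact twist maps (see \cite{S} for its
application to billiards).

\begin{Theorem} The function $\beta$ is differentiable at every irrational point. It is differentiable at $m/n$ if
and only if there is an invariant graph consisting of periodic points of period $n$ and rotation number $m/n$.
\end{Theorem}

Under the hypothesis of Theorem B, the concave function $\beta$ is therefore $C^1$ on $(0,1)$,
and for each rational $\rho\in(0,1)$ there is such a graph $\Gamma_\rho$. Put
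\[c(\rho):=\int_{\Gamma_\rho}x\,ds=U(s+1)-U(s).\]
Summing the inequality of Lemma \ref{graph} over closed polygons gives $\beta(\rho')\leq c(\rho)\rho'+b$
for all $\rho'$, with equality at $\rho'=\rho$. Hence $c(\rho)=\beta'(\rho)$.

The integrals of $x\,ds$ over the two boundary curves of $\cP$ are
\[c_+=\int_0^1h_T(\ga')\,ds,\qquad c_-=-\int_0^1h_T(-\ga')\,ds .\]
The numbers $c_+$ and $-c_-$ are the lengths of $\partial K$ in its two orientations.
They are the limits of the maximal lengths of inscribed $n$-gons, so $n\beta(1/n)\to c_+$ and
$n\beta(1-1/n)\to-c_-$. By concavity, $\beta'$ tends to $c_+$ at $0$ and to $c_-$ at $1$.
Since $\beta'$ is continuous, the numbers $c(\rho)$ are dense in $[c_-,c_+]$.

We claim that the union of the graphs $\Gamma_\rho$ is dense in $\cP$. Otherwise some open disc of area $\varepsilon>0$
misses all of them, and so lies either above or below each one. For a graph $\Gamma_\rho$ passing above the disc and a graph
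$\Gamma_{\rho'}$ passing below it, the graphs are disjoint because their rotation numbers differ, and the region between
them contains the disc. Thus $c(\rho)-c(\rho')\geq\varepsilon$. The same inequality holds if either graph
is replaced by the corresponding boundary curve. The numbers $c(\rho)$ then omit an interval of length $\varepsilon$
in $[c_-,c_+]$, which is a contradiction.

By Lemma \ref{graph}, the locally maximizing orbits are dense in $\cP$. They form a closed set, so every orbit is
locally maximizing, and Theorem A completes the proof.

\begin{Remark}{\rm Theorem A also settles the question in higher dimensions, in the sense that there are no further examples.
Let $K,T\subset\re^n$, $n\geq3$, have $C^2$ boundaries of positive curvature, and suppose that there are no conjugate points.
The proof of Lemma \ref{connected} applies without change, so the Hessian of ${\mathcal A}$ is negative semidefinite along every orbit.
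Choose a point $(q,p)$ of phase space and a unit vector $v$ tangent both to $\partial K$ at $q$ and to $\partial T$ at $p$.
Such a vector exists because $n\geq3$. Vary only $q$ and $p$, with $\delta q=v$ and $\delta p=-v$.
The mixed term of the Hessian equals $2$. The diagonal terms are bounded by a constant times the lengths of the
chords of $K$ and $T$ through $q$ and $p$, and these tend to zero as $(q,p)$ approaches a grazing direction.
This is a contradiction, so conjugate points always exist when $n\geq3$. For the Euclidean norm, see \cite{B2}.
}
\end{Remark}

\end{document}
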